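\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\sm}{\setminus}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{Exotic smoothings of open 4-manifolds that survive in every cover}
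\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth structures on 4-manifolds that stay distinct in all covering spaces. We show that every connected, noncompact 4-manifold, orientable or not, has continuum many smooth structures whose universal covers are pairwise non-diffeomorphic. Consequently a free, proper action of a discrete group on a connected 4-manifold preserves uncountably many diffeomorphism types of smooth structures if and only if the quotient is noncompact.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{smoothing} of a topological 4-manifold is a smooth structure on it, and a 4-manifold is \emph{open} if it is connected and noncompact, with empty boundary. Different smoothings can have diffeomorphic lifts to a cover: the exotic $\RP^4$ of Fintushel and Stern \cite{FS81} is covered by the standard $S^4$. Our main theorem gives, on every open 4-manifold, many smoothings for which this never happens.

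\begin{theorem}\label{thm:main}
Let $M$ be an open topological 4-manifold. There are smoothings $M_\cP$ of $M$, one for each set $\cP$ of primes, such that some cover of $M_\cP$ embeds smoothly in some cover of $M_\cQ$ if and only if $\cP\subseteq\cQ$. In particular, $M$ has continuum many smoothings whose universal covers are pairwise non-diffeomorphic.
\end{theorem}

Here covers are connected and may be trivial or infinite. Embeddings need not be proper or respect orientations. There is no hypothesis on the orientability, the fundamental group, or the ends of $M$. The theorem determines which free actions have uncountably many invariant smoothings.

\begin{corollary}\label{cor:actions}
Let a discrete group $G$ act freely and properly on a connected topological 4-manifold $W$ without boundary. If $W/G$ is noncompact, then $W$ has continuum many $G$-invariant smoothings, no two of which are diffeomorphic, even non-equivariantly. If $W/G$ is compact, the $G$-invariant smoothings fall into at most countably many diffeomorphism types.
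\end{corollary}

Quinn \cite{Qui82} proved that every open 4-manifold has a smoothing. Gompf \cite[Question~1.1]{Gom17} records the question of whether it must have more than one, infinitely many, or uncountably many. The case of trivial $G$ in Corollary~\ref{cor:actions} answers this, and the corollary is its equivariant form.

Uncountable families were found on $\R^4$ by Taubes \cite{Tau87}, and under definiteness hypotheses on an end in \cite{Gom93} and \cite[Section~9.4]{GS99}. Bi\v{z}aca--Etnyre \cite{BE98} found infinite families when there is a collared end, and Taylor \cite{Tay97} did so under bounds on the 3-handles and the second homology. The work closest to ours is that of Gompf \cite{Gom17}. He treats manifolds with no 3-handles, including nonorientable ones, by choosing Casson handles so that the adjunction inequality holds in a cover. The main task in this paper is to obtain such control in the presence of arbitrary 3-handles.

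For a prime $q$, we call an oriented, smooth, open 4-manifold \emph{$q$-tight} if, roughly, its compact subsets embed in closed 4-manifolds whose Seiberg--Witten invariants are nonzero modulo $q$; see Definition~\ref{def:tight}. Theorem~\ref{thm:main} follows from the next two results.

\begin{theorem}\label{thm:tight}
Every open 4-manifold has a smoothing whose universal cover is $q$-tight for every prime $q$, with both orientations.
\end{theorem}

\begin{theorem}\label{thm:Rp}
For each prime $p$ there is an oriented smoothing $R_p$ of $\R^4$ that is $q$-tight with both orientations for every prime $q\neq p$, but has no orientation-preserving smooth embedding in a $p$-tight manifold.
\end{theorem}

Our constructions use Casson handles, so they do not address the following question about closed manifolds.

\begin{question}
Let $N$ be a closed, smooth, nonorientable 4-manifold. Does $N\# k(S^2\times S^2)$, for some $k$, have infinitely many smoothings with pairwise non-diffeomorphic universal covers?
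\end{question}

\subsection*{Proof strategy}
If $M$ is nonorientable then deck transformations reverse the orientation of $\wt M$, so we need a source of nonzero invariants that works for both orientations. Surface bundles over surfaces provide one \cite{Thu76}. We construct a proper degree one map $X\to M$, where $X$ fibres over a closed surface with noncompact fibre and one double fibre. Compare the symplectic domination of closed, oriented manifolds by Fine--Panov \cite{FP21}. To obtain $X$, we write an involution of the fibre as a product of boundedly many commutators, using theorems of Galatius--Randal-Williams \cite{GRW17} and Burago--Ivanov--Polterovich \cite{BIP08}.

Next we kill the kernel of $\pi_1(X)\to\pi_1(M)$ along tori, as in \cite{Gom95}. A bordism argument in the style of Kreck \cite{Kre99} shows that the result is stably diffeomorphic to $M$. Replacing the new 2-handles by Casson handles then gives a tight manifold that contains $M$ topologically. For Theorem~\ref{thm:Rp}, we use the reverse engineering of \cite{FPS07} to multiply a Seiberg--Witten invariant by $p$, and the stable classification of topological 4-manifolds to confine this operation to a topological ball.

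\subsection*{Examples}
The same manifold illustrates both the conclusion and the need for a double fibre.

\begin{example}
Let $M=(\RP^2\times\RP^2)\sm\{\mathrm{pt}\}$. Then $\wt M$ is $S^2\times S^2$ with four points removed. It has continuum many smoothings that are invariant under $\Z/2\times\Z/2$. In the one given by Theorem~\ref{thm:tight}, neither factor class is represented by a smoothly embedded sphere, by Theorem~\ref{thm:SW}\,(ii).
\end{example}

\begin{example}
Suppose that $X$ is a surface bundle over an orientable surface, so that $w_3(X)=0$. For $x\in H^1_c(X;\Z/2)$, the Wu formula gives $(w_1x)^2+x^4=w_3x=0$. The left hand side is nonzero on the manifold $M$ of the previous example, when $x$ is the generator from one factor. So there is no proper map $X\to M$ of degree one that preserves $w_1$.
\end{example}

\subsection*{Organisation}
Section~\ref{sec:tight} introduces tightness. Section~\ref{sec:surfaces} treats mapping class groups of surfaces equipped with a map to a space, and these are used in Section~\ref{sec:domination} to construct $X\to M$. We prove Theorem~\ref{thm:tight} in Section~\ref{sec:smoothing} and Theorem~\ref{thm:Rp} in Section~\ref{sec:Rp}. Theorem~\ref{thm:main} and Corollary~\ref{cor:actions} are deduced in Section~\ref{sec:main}.

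\subsection*{Conventions}
Manifolds are second countable, and smooth unless stated otherwise. A set is \emph{bounded} if it has compact closure. A locally finite family of loops is \emph{properly null-homotopic} if it bounds a locally finite family of singular discs.

A locally finite family of compact, connected subsets of a manifold is \emph{ubiquitous} if the manifold has a locally finite cover by compact, connected submanifolds, each of which meets a member of the family. Each point can then be joined to a member by a path of bounded length in one of these submanifolds. Hence any locally finite family of points can be joined to members by a locally finite family of paths. Also, if the members lift to a covering space, then each unbounded component of the complement of a compact set in that space contains a lift of a member.

\section{Tight 4-manifolds}\label{sec:tight}

\subsection{Seiberg--Witten invariants}
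Let $X$ be a closed, connected, oriented 4-manifold with $b^+\geq2$. We record its Seiberg--Witten invariants in the group ring element
\[\SW_X=\sum_{\mathfrak s}\SW_X(\mathfrak s)\,PD(c_1(\mathfrak s))\in\Z[H_2(X;\Q)],\]
which is defined up to sign.

\begin{definition}
Such an $X$ is \emph{$q$-good} if $\SW_X\not\equiv0 \bmod q$. A \emph{port} in $X$ is an embedded torus with trivial normal bundle that is nonzero in $H_2(X;\Q)$.
\end{definition}

We use the following known results, in which all closed manifolds have $b^+\geq 2$.

\begin{theorem}\label{thm:SW}\leavevmode
\begin{enumerate}[(i)]
\item \cite{Tau94,Tau95} If $X$ is symplectic, then some coefficient of $\SW_X$ is $\pm1$.
\item \cite{FS95} If $X$ contains an embedded sphere of square zero that is nonzero in $H_2(X;\Q)$, then $\SW_X=0$.
\item \cite{Tau01} Let $X$ be a fibre sum of $X_1$ and $X_2$ along ports $T_1$ and $T_2$. Let $H$ be the quotient of $H_2(X_1;\Q)\oplus H_2(X_2;\Q)$ identifying $[T_1]$ and $[T_2]$ to a class $t$. The subspace of $H_2(X;\Q)$ spanned by classes from $X_1\sm T_1$ and $X_2\sm T_2$ supports $\SW_X$ and maps naturally to $H$. The image of $\SW_X$ in $\Z[H]$ is $\pm\SW_{X_1}\SW_{X_2}(t-t^{-1})^2$.
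\item \cite{MMS97}, \cite[Theorem~1]{FPS07} Let $\Lambda\subseteq X_0$ be a null-homologous torus with meridian $\mu$. Let $\lambda\subseteq\partial\nu\Lambda$ be a push-off of an essential simple closed curve on $\Lambda$, and suppose that $\lambda$ is null-homologous in $X_0\sm\Lambda$. Let $X_k$ be obtained by regluing $\nu\Lambda$ with meridian $\mu+k\lambda$. The spaces $H_2(X_k;\Q)$ are canonically identified and, for suitable signs, $\SW_{X_k}=\SW_{X_0}+kD$ with $D$ independent of $k$.
\end{enumerate}
\end{theorem}

In (iii), each $H_2(X_i;\Q)$ injects into $H$, and $\mathbb F_q[H]$ is a domain. So a fibre sum of $q$-good manifolds along ports is $q$-good, and ports disjoint from $T_1$ and $T_2$ remain ports.

\subsection{Tightness}

\begin{definition}\label{def:tight}
A compact, connected, oriented 4-manifold $C$ is \emph{$q$-closable} if it has an orientation-preserving embedding in a $q$-good manifold $X$ such that every component of $X\sm C$ contains a port. An oriented, open 4-manifold is \emph{$q$-tight} if it is exhausted by $q$-closable submanifolds.
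\end{definition}

For end sums we refer to \cite{Gom85,CG19}.

\begin{lemma}\label{lem:tight}
Let $N$ be $q$-tight.
\begin{enumerate}[(i)]
\item If $N'\subseteq N$ is open and connected, and no component of $N\sm N'$ is compact, then $N'$ is $q$-tight.
\item An oriented end sum of $N$ with $q$-tight manifolds $N_j$, along a locally finite family of disjoint rays in $N$, is $q$-tight.
\end{enumerate}
\end{lemma}

\begin{proof}
First note that every compact, connected, codimension zero $C\subseteq N$ with no bounded complementary component is $q$-closable. Indeed, choose a $q$-closable $C'$ with $C\subseteq\Int C'$, and an embedding $C'\subseteq X$ as in the definition. From each boundary component of $C$ there is a path in $C'\sm \Int C$ to $\partial C'$. So each component of $X\sm C$ contains a component of $X\sm C'$.

For (i), exhaust $N'$ by submanifolds $C$ such that no component of $N'\sm C$ is bounded in $N'$. A bounded component of $N\sm C$ cannot meet $N\sm N'$, whose components are closed, noncompact and disjoint from $C$. Hence there is no such component, and $C$ is $q$-closable.

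For (ii), the end sum is exhausted by finite boundary connected sums of $q$-closable manifolds. So it suffices to show that $C_1\natural C_2$ is $q$-closable when $C_1\subseteq X_1$ and $C_2\subseteq X_2$ are. Take the fibre sum along ports in the two complementary regions adjacent to the boundary components being joined, and run a 1-handle through the neck. The merged region contains a parallel copy of the torus, and the other regions keep their ports.
\end{proof}

\subsection{Casson handles}
The next lemma uses common refinements as in \cite[Section~3]{Gom17}.

\begin{lemma}\label{lem:casson}
Let $V$ be obtained from $T^2\times D^2$ by surgering disjoint copies of the two circle factors, and then summing with finitely many $S^2$-bundles over $S^2$. Then $V\sm\{\mathrm{pt}\}$ has a smoothing $V^c$, standard near the boundary, with the following property. For each orientation of $V$, there is a closed symplectic 4-manifold $E$ with $b^+\geq2$ and disjoint ports $T$ and $T'$, together with an orientation-preserving embedding $V^c\to E\sm(\Int\nu T\cup T')$ that takes $\partial V$ onto $\partial\nu T$ and preserves meridians.
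\end{lemma}

\begin{proof}
The manifold $V$ is built from a 0-handle and 2-handles. So $V\sm\{\mathrm{pt}\}$ is a half-open collar on $\partial V$ with open 2-handles attached along a framed link $\ell$.

Let $E=E(n)\#\ol{\CP}{}^2$, and let $T$ be an elliptic fibre. Let $T'$ be the torus in a nucleus $N(2)$ that is disjoint from $T$ and from a section \cite{GM93}. The exterior $E^\circ$ of $T\cup T'$ is simply connected. For $n$ large, its intersection form has an orthogonal summand consisting of $\langle-1\rangle$ and one hyperbolic plane $\langle e_i,f_i\rangle$ for each component $\ell_i$ of $\ell$.

Fix an orientation of $V$, and identify $\partial V$ with $\partial\nu T$ accordingly. Choose singular discs $d_i\subseteq E^\circ$ bounded by the $\ell_i$. By adding spheres, make them orthogonal to the hyperbolic planes. Using the class of square $-1$, make each self-intersection $d_i\cdot d_i$ even, where this is measured with the framing of $\ell_i$. After replacing $d_i$ by $d_i+e_i+\sum_jc_{ij}f_j$ for suitable integers $c_{ij}$, we have $d_i\cdot d_j=0$, $d_i\cdot f_j=\delta_{ij}$ and $f_j\cdot f_j=0$ for all $i,j$. These are the hypotheses of Casson's embedding theorem \cite[Lecture~I]{Cas86}, which gives disjoint Casson handles in $E^\circ$ attached along the framed link $\ell$.

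Do this for both orientations. Any two Casson handles have a common refinement, which embeds in each relative to the attaching region \cite[Section~2]{Gom17}. Define $V^c$ by attaching these refinements to the collar. By Freedman \cite{Fre82}, it is homeomorphic to $V\sm\{\mathrm{pt}\}$.
\end{proof}

\begin{corollary}\label{cor:casson}
Let $X$ be $q$-good, with disjoint ports $T_1,\dots,T_n$, where $n\geq1$. Let $N$ be obtained by replacing each $\nu T_i$ with a manifold $V_i^c$ as above. Then $N$ embeds in a $q$-good manifold $X'$, in which the ports of $X$ that miss the $T_i$ are still ports. Moreover each end of $N$ is joined to a port of $X'$ by a path outside any given compact subset of $N$. In particular $N$ is $q$-tight.
\end{corollary}

\begin{proof}
Let $X'$ be the fibre sum of $X$ with the corresponding manifolds $E$. Exhaust $V_i^c$ by compact submanifolds that contain $\partial V_i$ and have connected complement. The complement of such a submanifold in $E\sm\Int\nu T$ is connected and contains $T'$.
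\end{proof}

\section{Surfaces over a space}\label{sec:surfaces}

Let $K$ be a space with a double cover $w$. When $K$ lies in a 4-manifold, we use the orientation cover of that manifold. A map $\rho$ from a manifold to $K$ is \emph{oriented} if it comes with an isomorphism between $\rho^*w$ and the orientation cover of the source. A \emph{surface over $K$} is a surface $P$ with an oriented map $\rho\colon P\to K$. It is \emph{full} if it is compact and connected, has nonempty boundary, and $\rho$ is surjective on $\pi_1$. To \emph{stabilise} $P$ is to take its connected sum with a torus on which $\rho$ is constant.

An \emph{automorphism} of $P$ is a diffeomorphism $\phi$ together with a homotopy of oriented maps from $\rho\phi$ to $\rho$. Thus it extends $\rho$ to an oriented map on the mapping torus $\mathsf T(\phi)$. For compact $P$, let $\Gamma(P)$ be the group of deformation classes of automorphisms that are trivial near $\partial P$. An expression for $\phi$ as a product of $g$ commutators gives a $P$-bundle over a genus $g$ surface with one boundary circle, and an oriented map from this bundle to $K$ that extends the map on $\mathsf T(\phi)$.

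A \emph{$\xi$-structure} on a manifold $Z$ consists of an oriented map to $K$, a rank two bundle $\cV$, and a stable isomorphism $TZ\simeq\cV$. Write $\Omega_n^\xi(K)$ for the bordism group. A surface bundle over a framed manifold, with an oriented map to $K$, has a $\xi$-structure in which $\cV$ is the vertical tangent bundle. For mapping tori we use the framing of $S^1$ that extends over $D^2$. For $\phi\in\Gamma(P)$, put
\[[\phi]=[\mathsf T(\phi)\cup(\partial P\times D^2)]\in\Omega_3^\xi(K).\]

\begin{theorem}[Galatius--Randal-Williams]\label{thm:GRW}
Let $K$ be a connected, finite complex, and let $P$ be a full surface over $K$.
\begin{enumerate}[(i)]
\item A diffeomorphism $\gamma$ of $\partial P$ that preserves the oriented map $\rho$ extends to an automorphism of some stabilisation of $P$.
\item The map $\phi\mapsto[\phi]$ induces an isomorphism $\operatorname{colim}_g H_1(\Gamma(P\#gT^2))\to\Omega_3^\xi(K)$.
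\end{enumerate}
\end{theorem}

\begin{proof}
Let $\theta$ be the homotopy pullback of $w\colon K\to B\mathrm O(1)$ along $\det\colon B\mathrm O(2)\to B\mathrm O(1)$. A $\theta$-structure on a surface amounts to an oriented map to $K$, and $\pi_{n-2}MT\theta=\Omega^\xi_n(K)$. The case $2n=2$ of \cite[Theorem~1.5]{GRW17} says that the moduli space of full surfaces with fixed boundary, after infinite stabilisation, maps to $\Omega^\infty MT\theta$ by a homology isomorphism. On $H_1$ this is (ii).

On $H_0$ it says that two full surfaces with the same boundary are stably isomorphic if their difference vanishes in $\Omega_2^\xi(K)$. The groups $\pi_iMT\mathrm{SO}(2)$ are $\Z,0,\Z$ for $i=-2,-1,0$, and the last is detected by the Euler number. By the Atiyah--Hirzebruch spectral sequence, the difference is therefore detected by its class in $H_2(K;\Z^w)$ and the difference of the Euler characteristics. Both vanish when we compare $P$ with the copy of $P$ whose boundary is reparametrised by $\gamma$. This proves (i).
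\end{proof}

Part (ii) gives no bound on the number of commutators needed to express an element. We obtain one by enlarging the surface.

\begin{lemma}\label{lem:two}
Let $K$ be a connected, finite complex. Let $P'$ be a surface over $K$, obtained from a compact, connected surface $P$ by adding an exterior collar along its nonempty boundary. Let $\cD$ consist of one disc in each component of the collar. Suppose that $\phi\in\Gamma(P)$ becomes a product of commutators after stabilising $P$. Then there is a compact surface $\cR$ over $K$, with $\partial\cR=\partial\cD$, such that $\phi$ is a product of two commutators in $\Gamma((P'\sm\cD)\cup\cR)$.
\end{lemma}

\begin{proof}
Add the stabilising tori inside $\cD$, and enlarge $P$ to a subsurface $P_0$ that contains them, leaving part of each disc of $\cD$ in the remaining collar. Then $\phi$ is a product of $m$ commutators in $\Gamma(P_0)$, for some $m$.

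Add $m$ disjoint copies $P_i\cup-P_i$ of the double of $P_0$. Add tubes over paths in $K$, with feet in the $-P_i$ and in the remaining parts of $\cD$, so that the complement of $P_0\sqcup\dots\sqcup P_m$ becomes full. Apply Theorem~\ref{thm:GRW}\,(i) to this complement. After further stabilisation we obtain an automorphism $h$, trivial near $\partial P'$, that cyclically permutes $P_0,\dots,P_m$. The conjugates of the image of $\Gamma(P_0)$ by $1,h,\dots,h^m$ commute pairwise. In this situation every product of $m$ commutators in that image is a product of two commutators in the ambient group \cite[Theorem~2.2]{BIP08}.
\end{proof}

We also use that the mapping class group of a compact, connected, oriented surface of genus at least three, with any number of boundary circles, is perfect \cite{Kor02}.

\section{Every open 4-manifold is dominated by a surface bundle with a double fibre}\label{sec:domination}

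This section proves the following theorem.

\begin{theorem}\label{thm:domination}
Let $M$ be a smooth, open 4-manifold. There is a connected 4-manifold $X$, a proper oriented map $f\colon X\to M$ of degree one, and a ubiquitous family of disjoint tori $T_j\subseteq X$ with trivial normal bundles, such that the following hold.
\begin{enumerate}[(i)]
\item Every locally finite family of paths in $M$, with chosen lifts of the endpoints to $X$, is properly homotopic rel.\ endpoints to the image of a locally finite family of paths between these lifts.
\item The circle factors of the $T_j$ are properly null-homotopic in $M$. Every locally finite family of loops in $X$ that is properly null-homotopic in $M$ becomes properly null-homotopic in $X$ once discs are attached along these circle factors.
\item Let $\wt X$ be the pullback of the universal cover of $M$, with either orientation. Every compact $C\subseteq\wt X$ has a neighbourhood that embeds, preserving orientations, in a closed symplectic 4-manifold with $b^+\geq2$, in such a way that each lift of a $T_j$ in $C$ becomes a port.
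\end{enumerate}
\end{theorem}

\subsection{The fibre}
Exhaust $M$ by compact, connected, codimension zero submanifolds $M_n\subseteq\Int M_{n+1}$. Choose disjoint bicollars $N_e$ of the components of the $\partial M_n$, and call them \emph{walls}. The closures $W_v$ of the complementary components are the \emph{cores}. A core is \emph{even} or \emph{odd} according to the parity of the least $n$ with $W_v\subseteq M_n$. Each wall meets an even core in a connected hypersurface $Y_e^+$, and an odd core in $Y_e^-$. Let $K_v$ be the union of $W_v$ and its adjacent walls. The $K_v$ of a given parity are pairwise disjoint.

\begin{lemma}\label{lem:split}
There is a stable isomorphism $TM\simeq\cV\oplus L$, where $\cV$ has rank two and $L$ is a complex line bundle.
\end{lemma}

\begin{proof}
Let $\tau$ generate the deck group $C_2$ of the orientation cover $\widehat M$. There is an exact sequence of local systems
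\[0\to\Z\oplus\Z^w\to\Z[C_2]\oplus\Z/2\to(\Z/2)[C_2]\to0.\]
The maps are $(a,b)\mapsto(a(1+\tau)+b(1-\tau),a+b)$ and $(x,y)\mapsto x+y(1+\tau)$. By Teichner--Vogt, every oriented 4-manifold, compact or not, is spin$^c$; see \cite[Section~5.7]{GS99}. So $w_2(\widehat M)$ lifts to a class $c\in H^2(\widehat M;\Z)=H^2(M;\Z[C_2])$. The pair $(c,w_2(M))$ maps to zero. Hence $w_2(M)\equiv e_1+e_2 \bmod 2$ for some $e_1\in H^2(M;\Z)$ and $e_2\in H^2(M;\Z^w)$.

Let $c_1(L)=e_1$, and let $\cV$ have orientation cover $w$ and twisted Euler class $e_2$. Since $M$ has the homotopy type of a 3-complex, stable bundles over $M$ are determined by $w_1$ and $w_2$.
\end{proof}

Let $S\subseteq M$ be a properly embedded, co-oriented surface dual to $c_1(L)$, transverse to the $Y_e^\pm$. Any such surface is the zero set of a transverse section of $L$, and we are free to add small spheres and tubes to it. So we may assume that $S$ meets every $Y^\pm_e$, and that its intersection with each core or wall is full over that core or wall.

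Add one trivial handle to $S$ in each wall, and three in each core. Choose a double cover $F\to S$ that is nontrivial over the handle in each wall, nontrivial in a fixed way over the first two handles in each core, and trivial over the third. Let $\iota$ be the deck involution and let $\rho\colon F\to M$ be the resulting oriented map. Put
\[F_e=\rho^{-1}(N_e),\qquad F_v=\rho^{-1}(K_v),\qquad c_e^\pm=\rho^{-1}(Y_e^\pm).\]
The preimage of each core or wall is full over it, because any loop in $S$ can be made to lift by adding a loop on a trivial handle.

A further trivial handle in $S\cap N_e$, over which the cover is trivial, stabilises $F_e$ twice. The group $\Omega_3^\xi(N_e)$ is finitely generated. So by Theorem~\ref{thm:GRW}, after adding enough handles we may assume:
\begin{enumerate}[(W1)]
\item $F_e$ has an automorphism over $N_e$ that equals $\iota$ near $c_e^+$ and is trivial near $c_e^-$;
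\item $\Gamma(F_e)\to\Omega_3^\xi(N_e)$ is surjective.
\end{enumerate}

Let $M^\circ=M\sm\Int\nu S$. We map it to $M$ by shrinking the normal discs of $S$, preserving the cores and walls.

\begin{lemma}\label{lem:xi}
The boundary $\partial M^\circ$ can be identified with $\mathsf T(\iota)$ over $S$, and the $\xi$-structure of $\mathsf T(\iota)$ extends over $M^\circ$.
\end{lemma}

\begin{proof}
The surface $S$ is connected and noncompact, so it has the homotopy type of a graph. Hence $L|_S$ is trivial and $\partial M^\circ=S\times S^1$. Also $F=\{(x,\zeta)\mid\zeta^2=g(x)\}$ for some $g\colon S\to S^1$. The map $\pi(x,\zeta)=\zeta^2/g(x)$ fibres $\partial M^\circ$ with fibre $F$ and monodromy $\iota$.

The section cutting out $S$ trivialises $L$ over $M^\circ$, so Lemma~\ref{lem:split} gives $M^\circ$ a $\xi$-structure. On the boundary this is the product of a $\xi$-structure on $S$ with the rotation-invariant framing of $S^1$.

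If we gave the base of $\pi$ the rotation-invariant framing, the $\xi$-structure of $\mathsf T(\iota)$ would also be such a product. Passing to the bounding framing twists it by the composite of $\pi$ with $S^1\to\mathrm{SO}$. Since $\pi_1(\mathrm{SO})=\Z/2$, this composite is homotopic to a map that factors through $S$. So the structure is still a product. Finally, any two $\xi$-structures on $S$ with the given oriented map are homotopic, because $\mathrm O/\mathrm O(2)$ is simply connected.
\end{proof}

\begin{lemma}\label{lem:fragment}
There are automorphisms $\iota_v$ of $F_v$ over $K_v$, trivial near $\partial F_v$ and equal to $\iota$ over $W_v$, with the following properties.
\begin{enumerate}[(i)]
\item We have $\iota=\iota_+\iota_-$, where $\iota_+$ and $\iota_-$ are the products of the even and the odd $\iota_v$.
\item We have $[\iota_v]=0\in\Omega_3^\xi(K_v)$.
\item For $x\in\Int W_v$ away from $\nu S$, the cycle $z_v=\mathsf T(\iota_v)\cup(\partial F_v\times D^2)$ is homologous in $M\sm\{x\}$ to $\pm\partial W_v$, with $\Z^w$ coefficients.
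\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be a core, a wall, or one of the $K_v$. Let $\phi$ be an automorphism of $\rho^{-1}(K)$ over $K$ that is either $\iota$ or trivial near each $c_e^\pm$ in the boundary. Close up $\mathsf T(\phi)$ using $M^\circ\cap Y_e^\pm$ in the first case and $c_e^\pm\times D^2$ in the second. By Lemma~\ref{lem:xi} this defines a class $[\phi]\in\Omega_3^\xi(K)$, extending the earlier notation. It has three properties.
\begin{enumerate}[(a)]
\item We have $[\iota]=0$, since the closed manifold is $\partial(M^\circ\cap K)$.
\item It is additive under gluing along $c_e^\pm$, since the two caps cancel.
\item We have $[\phi\phi']=[\phi]+[\phi']$, provided that near each $c_e^\pm$ at least one factor is trivial. A bordism is given by the bundle over a planar pair of pants.
\end{enumerate}
By (W1), (W2) and (c), there is an automorphism $\kappa_e$ as in (W1) with $[\kappa_e]=0$. Then also $[\kappa_e^{-1}\iota]=0$, by (a) and (c). Define $\iota_v$ to be $\iota$ over $W_v$. Over an adjacent wall, define it to be $\kappa_e$ if $v$ is even and $\kappa_e^{-1}\iota$ if $v$ is odd. Then (i) is clear. By (b), $z_v$ is bordant to $\partial(M^\circ\cap W_v)$ by a bordism that maps to the union of $S$ and the walls. This gives (ii) and (iii).
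\end{proof}

\subsection{The bundle}
In each core, let the \emph{hub} $Q_v\subseteq F$ be the preimage of the genus two subsurface formed by the first two trivial handles. It is an $\iota$-invariant surface of genus three, and we identify all hubs with one model $Q$. Let $H_v\subseteq F$ be a one-holed torus lying over the third handle. Homotope $S\to M$ inside small balls so that $\rho$ is constant on $Q_v$ and on $H_v$.

In $Q$ choose disjoint parametrised discs $D_1,\dots,D_4$ that $\iota$ permutes as $(12)(34)$, and a disc $\Delta$ containing all four. Choose a diffeomorphism $\epsilon$ of $Q$, isotopic to the identity rel.\ boundary, that agrees with $\iota$ on $\Delta$. Consider the mapping class group of $Q$ rel.\ boundary in which the four parametrised discs may be permuted. It is an extension of the symmetric group $S_4$ by a perfect group. Since $(12)(34)$ is a commutator in $S_4$, we can write
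\begin{equation}\label{eq:epsilon}
\epsilon=[\sigma_1,\sigma_1']\cdots[\sigma_c,\sigma_c']
\end{equation}
in this group. We use the same letters for the diffeomorphisms of $F$ given by these maps on all hubs at once, and write $\epsilon_v$ for $\epsilon$ on $Q_v$ alone.

Put $\iota_v'=\epsilon_v^{-1}\iota_v$. It is supported on the full surface $P_v=F_v\sm\Int\Delta_v$, and $[\iota_v']=0$. By Theorem~\ref{thm:GRW}\,(ii), it becomes a product of commutators after stabilising $P_v$. Since $\iota_+$ is trivial over the odd cores, we have
\begin{equation}\label{eq:iota}
\iota=\epsilon\,\iota_+'\,\iota_-',
\end{equation}
where $\iota'_\pm$ are the products of the even and the odd $\iota_v'$.

We now apply Lemma~\ref{lem:two} to every $P_v$. Each boundary circle of $P_v$ has an exterior collar lying over some core. Extend this collar by a thin finger into the disc $D_1$ of the hub of that core, and choose a small disc in the tip of the finger. This defines $P_v'$ and $\cD_v$. In each $D_1$ choose one more small disc $D_*$. We call $D_*$, together with its copies in $D_2$, $D_3$ and $D_4$, a \emph{quadruple}. We make these choices so that:
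\begin{itemize}
\item the $P'_v$ of a given parity are pairwise disjoint;
\item the collars miss the $H_u$ and the quadruples;
\item each collar misses all the other small discs, and all copies of small discs in $D_2$, $D_3$ and $D_4$.
\end{itemize}
Lemma~\ref{lem:two} gives a surface $\cR_v$ over the union of $K_v$ and the adjacent cores. Replace $\cD_v$ by $\cR_v$, and make the identical replacement in $D_2$, $D_3$ and $D_4$. This is a locally finite modification, and we keep the name $F$ for the result.

The maps $\iota$, $\epsilon$, $\sigma_i$ and $\sigma'_i$ extend by permuting the four copies of each $\cR_v$, and the $\iota'_v$ extend by the identity. Then $\iota$ is still a free involution with $\rho\iota=\rho$, and \eqref{eq:epsilon} and \eqref{eq:iota} still hold. Each $\iota_v'$ is now a product of two commutators. For $v$ of one parity these have disjoint supports, so each of $\iota'_\pm$ is a product of two commutators. Adding two trivial commutators at the start, we obtain
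\begin{equation}\label{eq:relation}
\iota\simeq[a_1,b_1]\cdots[a_g,b_g],\qquad g=c+6,\qquad a_1=b_1=a_2=b_2=1.
\end{equation}
The construction has the following features.
\begin{enumerate}[(F1)]
\item Each $a_i$ and $b_i$ permutes the discs of every quadruple, with constant homotopy, by a permutation independent of the quadruple. The deformation in \eqref{eq:relation} is stationary on the quadruples.
\item For each $i$, both $a_i$ and $b_i$ are trivial on $H_v$ for all $v$ of at least one parity.
\item The quadruples, and the $H_v$ of either parity, are ubiquitous in $F$.
\end{enumerate}

Relation \eqref{eq:relation} gives an $F$-bundle over a genus $g$ surface with one boundary circle, whose boundary is $\mathsf T(\iota)$. Define $X$ by capping it off with $(F\times D^2)/(\iota\times-1)$. Then $X$ fibres over a closed, oriented surface $B$, with one double fibre. The oriented map to $M$ extends over the cap using $\rho$. The resulting map $f\colon X\to M$ is proper, since all our homotopies are assembled from locally finite families of compact ones.

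To compute its degree, take a generic point $x\in\Int W_v$, away from $\nu S$ and $\rho(F)$. Apart from pieces that map to the union of $\rho(F)$ and the walls, $X$ consists of one compact piece for each core $W_u$, namely the bundle given by the two commutators for $\iota'_u$. Up to chains that miss $x$, the boundary of this piece is $z_u$. Since $H_4(M;\Z^w)=0$, its local degree at $x$ depends only on the class of $z_u$ in $M\sm\{x\}$. By Lemma~\ref{lem:fragment}, this degree is $0$ for $u\neq v$ and $\pm1$ for $u=v$. Orient $B$ so that $f$ has degree one.

We next check Theorem~\ref{thm:domination}\,(i). Before the last modification, the preimage of each core and wall was full and each $c_e^\pm$ was nonempty. So a path in $M$ lifts to $F$ up to a homotopy inside the cores and walls that it visits. Removing small discs does not affect this. The points of each copy of $\cR_v$ can be joined to the rest of $F$ within that copy, so (i) holds for $\rho\colon F\to M$. It then holds for $f$, because $B$ is compact and so the points of $X$ can be joined to $F$ in a locally finite way.

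\subsection{The tori}
Let $\alpha_i,\alpha_i'\subseteq B$ be the pair of curves on the $i$th handle, with monodromies $a_i,b_i$. Let $m_v,l_v$ be a standard pair of curves on $H_v$. If $a_i$ and $b_i$ are trivial on $H_v$, then $X$ contains the product of $H_v$ with the $i$th handle, and $f$ is constant on it. For each such pair $(i,v)$ with $i\neq2$, take the tori $m_v\times\alpha_i$ and $m_v\times\alpha_i'$, made disjoint by using parallel copies of $m_v$. For $i=2$ take $l_v\times\alpha_2$ and $l_v\times\alpha_2'$ instead. These tori form a ubiquitous family.

Attach discs along their circle factors. We claim that any locally finite family of loops in $X$ can then be properly homotoped into $F$. Push the loops off the double fibre, and then into the preimage of a wedge of $2g$ circles in $B$. Each loop is now a concatenation of paths in $F$ and horizontal arcs over the circles. By (F2) and (F3), we can slide each horizontal arc to a nearby $H_v$ on which its monodromy is trivial. There it becomes a loop that has been killed. This proves the claim.

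It remains to kill the kernel in $F$. Triangulate $M$ and $F$, and make $\rho$ cellular. By the path lifting property, there is a proper map $s$ from the 1-skeleton of $M$ to $F$ such that $\rho s$ is properly homotopic to the inclusion. By the same property, join each vertex $y$ of $F$ to $s\rho(y)$ by a path that covers this homotopy, up to proper homotopy. Let $\{\beta_j\}$ consist of the loops $s(\partial\sigma)$, for the 2-cells $\sigma$ of $M$, and the loops that compare each edge of $F$ with its image under $s\rho$. This family is locally finite, and properly null-homotopic in $M$. Once the $\beta_j$ bound discs, $s$ extends over the 2-skeleton and $s\rho$ is properly homotopic to the identity on the 1-skeleton of $F$. Then every family of loops in $F$ that is properly null-homotopic in $M$ is properly null-homotopic.

The groups $\pi_1(H_v)$ have already been killed. So we may first reroute each $\beta_j$ to miss all the $H_v$, and then band it to a parallel copy of one nearby $m_v$. It is then disjoint from the copies of $m_v$ used above, and meets $l_v$ once. Over a neighbourhood $\alpha_1\times I$ of $\alpha_1$, the manifold $X$ is $F\times I\times\alpha_1$. Perturb the $\beta_j$ to a link in $F\times I$, and add the tori $\beta_j\times\alpha_1$ to our family. Their normal bundles are trivial, because the $\beta_j$ are null-homotopic in $M$ and hence orientation-preserving.

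This proves Theorem~\ref{thm:domination}\,(ii). Note also that each torus in the family meets, in a single point, a torus of square zero on which $f$ is constant. For example, $l_v\times\alpha_1'$ is dual to $m_v\times\alpha_1$, and also to $\beta_j\times\alpha_1$ for the appropriate $v$.

\subsection{Closing up}
We prove Theorem~\ref{thm:domination}\,(iii). Enlarge $C$ so that it contains the dual tori of all lifted tori in the original $C$, as well as two disjoint dual pairs. In any closed manifold containing the enlarged set, the original tori are then ports and $b^+\geq2$.

The manifold $\wt X$ fibres over $B$ with fibre the pullback $\wt F$, which is connected and oriented. Automorphisms of $F$ lift canonically to orientation-preserving diffeomorphisms of $\wt F$. So $\wt X$ is determined by a free involution $\iota$, diffeomorphisms $a_i,b_i$, and an isotopy $\psi_t$ from the identity with $\iota\psi_1=\prod[a_i,b_i]$. The lifted quadruples satisfy (F1).

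We choose compact, connected subsurfaces $F_0\subseteq F_1\subseteq F_2\subseteq F_3$ of $\wt F$, each much larger than the last and with no bounded complementary components.
\begin{itemize}
\item Take $F_0$ so large that any such fibration whose defining data, and their inverses, agree with ours on $F_0$ contains a neighbourhood of $C$.
\item Using (F3), take $F_1$ so that each component of $F_1\sm F_0$ contains the first disc of a lifted quadruple, all of whose discs lie in $F_1\sm F_0$.
\item Take $F_3$ to be $\iota$-invariant and of genus at least three.
\end{itemize}
Let $\ol F$ be the double of $F_3$, with its free involution $\iota$. For $i\geq3$, the restrictions of $a_i$ and $b_i$ to $F_2$ extend to diffeomorphisms $\ol a_i,\ol b_i$ of $\ol F$. This is because the complements in $\ol F$ of $F_2$ and of its images are connected, with the same boundary and Euler characteristic. Cut off $\psi_t$ outside $F_2$ to obtain an isotopy $\ol\psi_t$ of $\ol F$. If $F_2$ is large enough, then
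\[\eta=\iota\,\ol\psi_1\Bigl(\prod_{i\geq3}[\ol a_i,\ol b_i]\Bigr)^{-1}\]
is the identity on $F_1$. So $\eta$ is supported on the connected surface $P=\ol F\sm\Int F_1$, which has genus at least three. Thus $\eta$ is a product of commutators in the mapping class group of $P$.

Apply Lemma~\ref{lem:two} with $K$ a point. Use collars in $F_1\sm F_0$ whose fingers end in the first discs of the chosen quadruples and miss their other discs. As before, repeat the modification in the other three discs. By (F1), all the data extend over the modified closed surface. On this surface $\eta$ is isotopic to a product of two commutators, by diffeomorphisms and an isotopy supported outside $F_0$. Use these as the monodromies of the first two handles. We obtain a closed manifold $\ol X$ that contains a neighbourhood of $C$ and fibres over $B$, with one double fibre and with fibre genus at least two.

Thurston's argument \cite{Thu76} applies to $\ol X$. A multiple of the vertical Euler class is positive on the fibres. Over each disc in a finite cover of $B$, it is represented by the pullback of an area form on the fibre, which we take to be $\iota$-invariant at the double fibre. Patching with a partition of unity on $B$ gives a closed 2-form that is positive on all fibres. Adding a large multiple of an orbifold area form from $B$ makes it symplectic, and the two signs of the area form give the two orientations. This completes the proof of Theorem~\ref{thm:domination}. \qed

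\section{Every open 4-manifold has a tight smoothing}\label{sec:smoothing}

Give the open 4-manifold $M$ any smoothing \cite{Qui82}, and apply Theorem~\ref{thm:domination}. Let $X_1$ be obtained from $X$ by surgering the two circle factors of each $T_j$, inside $\nu T_j$.

\begin{lemma}\label{lem:stable}
After locally finite connected sums with $S^2$-bundles over $S^2$, the manifolds $X_1$ and $M$ become diffeomorphic, compatibly with the maps to $M$ on fundamental groups.
\end{lemma}

\begin{proof}
Proper oriented maps from 4-manifolds to $M$, up to proper bordism, form the cobordism group $M\mathrm{SO}^0(M)$; see \cite{Qui71}. Since $M$ has the homotopy type of a 3-complex and $\Omega_i^{\mathrm{SO}}=0$ for $i=1,2,3$, this group is $\Z$, detected by the degree. So there is a cobordism from $X$ to $M$ with a proper oriented map to $M$ extending $f$ and the identity.

Cut this cobordism at the middle level $Z$ of a locally finite handle decomposition. We obtain cobordisms from $X$ to $Z$ and from $M$ to $Z$, each with handles of index at most two. We will attach further handles along $Z$, to both cobordisms at once, extending the maps to $M$.

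First, for each 0-handle of either cobordism, attach a 1-handle that joins it to $X$ or $M$ respectively. This is possible since $f$ is surjective, and it cancels all the 0-handles. Next consider the 1-handles of the first cobordism. By Theorem~\ref{thm:domination}\,(i) there is a locally finite family of loops, properly null-homotopic in $M$, each of which runs once over its own 1-handle and otherwise lies in $X$. By general position they lie in $Z$, and they preserve orientation. Attaching 2-handles along them cancels these 1-handles. Do the same for the second cobordism.

Now $Z$ is obtained from $X$ by surgery on a locally finite family of loops that is properly null-homotopic in $M$, and it is obtained from $M$ in the same way. We may assume that the loops in $X$ miss the $\nu T_j$. Let $Z'$ be the result of also surgering the circle factors of the $T_j$. By Theorem~\ref{thm:domination}\,(ii) and general position, $Z'$ is obtained from each of $X_1$ and $M$ by surgery on a properly null-homotopic family of loops. In a 4-manifold such a family bounds a locally finite family of disjoint embedded discs, since double points can be pushed off the boundaries. So in both cases the surgeries are connected sums with $S^2$-bundles.
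\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Since the $T_j$ are ubiquitous, we can slide the summands added to $X_1$ into the surgered neighbourhoods of the $T_j$, finitely many into each. Thus the manifold $Z'$ of Lemma~\ref{lem:stable} is obtained from $X$ by replacing each $\nu T_j$ with a manifold $V_j$ as in Lemma~\ref{lem:casson}. Let $X_2$ be the result of using $V_j^c$ instead. It is homeomorphic to the complement of a closed, discrete set in $Z'$. Its universal cover $\wt X_2$ is obtained from $\wt X$ by making the same replacement at every lifted torus.

We show that $\wt X_2$ is $q$-tight, for any $q$ and either orientation. Exhaust $\wt X$ by compact, connected submanifolds $C$ that have no bounded complementary components, and that contain or miss each lift of each $\nu T_j$. By ubiquity, every component of $\wt X\sm C$ contains a lifted torus. Apply Theorem~\ref{thm:domination}\,(iii) to a compact set that contains $C$, one such torus in each complementary component, and paths in these components joining the tori to all the components of $\partial C$. We obtain an embedding of $C$ in a symplectic manifold, which is $q$-good by Theorem~\ref{thm:SW}\,(i). The tori in $C$ are ports, and each complementary component contains a port. Now apply Corollary~\ref{cor:casson} to the tori in $C$. It shows that replacing their neighbourhoods by large compact pieces of the $V_j^c$ gives a $q$-closable manifold. These manifolds exhaust $\wt X_2$.

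Finally, $X_2$ is homeomorphic to a locally finite connected sum of $M$ with $S^2$-bundles, with a discrete set removed. We may assume that the punctures lie outside the summands. Join each summand and each puncture to infinity by a ray, using a locally finite family of disjoint rays. Delete the summands and the rays. What remains is an open subset $M_0\subseteq X_2$ that is homeomorphic to $M$ and carries the fundamental group. No component of $X_2\sm M_0$ is compact, and the same holds in the universal covers. So $\wt M_0$ is $q$-tight with both orientations, by Lemma~\ref{lem:tight}\,(i).
\end{proof}

\section{An exotic $\R^4$ for each prime}\label{sec:Rp}

We prove Theorem~\ref{thm:Rp}. The plan is to find a torus and a knot trace inside a topological ball, such that the trace obstructs tightness and a surgery on the torus removes the obstruction at all primes but $p$.

\subsection{A family of torus surgeries}
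Let $\Sigma$ be a closed, oriented surface of genus two. Denote standard curves on the first factor of $\Sigma\times\Sigma$ by $a,b,a',b'$, and on the second by $c,d,c',d'$. Let $Y_k$ be obtained by regluing a neighbourhood of $T=a\times c$ with meridian $a+k\mu_T$, using the product framing.

Let $\Lambda\subseteq Y_0$ be the core torus, with meridian $a$, and let $\lambda=\mu_T$. The 3-manifold $(b\times\Sigma)\sm\nu T$ shows that $\Lambda$ is null-homologous. The punctured torus $(b\times d)\sm\nu T$ shows that $\lambda$ is null-homologous in $Y_0\sm\Lambda$. Thus the $Y_k$ form a family as in Theorem~\ref{thm:SW}\,(iv).

The annulus $(a\times d)\sm\nu T$ is capped off in $Y_0$ by two meridian discs, giving an embedded sphere $S_0$ of square zero. It meets the torus $b\times c_1$ once, where $c_1$ is a parallel copy of $c$. So $\SW_{Y_0}=0$. On the other hand, $Y_1$ is a Luttinger surgery on $\Sigma\times\Sigma$ for the product forms of both orientations, so it is symplectic with both orientations \cite{ADK03}. Hence $\SW_{Y_p}=\pm p\,\SW_{Y_1}$ for both orientations, and $Y_p$ is $q$-good with both orientations for all primes $q\neq p$.

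Using parallel copies, the five tori
\[b\times c',\quad b\times d',\quad a'\times c,\quad a'\times d,\quad b'\times c'\]
are pairwise disjoint. They and their dual tori miss a neighbourhood of $(a\cup b)\times(c\cup d)$, so they are ports in every $Y_k$. Let $Z_k$ be obtained from $Y_k$ by replacing their neighbourhoods with copies of $V^c$, where $V$ includes a twisted $S^2$-bundle summand. By Corollary~\ref{cor:casson}, $Z_p$ is $q$-tight with both orientations for $q\neq p$. The manifold $Z_0$ is homeomorphic to the complement of five points in a closed smooth manifold $\ol Z_0$.

\begin{lemma}\label{lem:Z0}
We have $\pi_1(Z_0\sm\Lambda)\cong\Z$, generated by the meridian. The manifold $Z_0$ is simply connected and contains a smooth copy of punctured $\CP^2\#\ol{\CP}{}^2$.
\end{lemma}

\begin{proof}
The replacements kill all the standard generators except $a$. The meridian $\mu_T$ is a commutator of two loops on the punctured torus $b\times d$. One of them is freely homotopic in the complement of $T$ to the loop $b$ on $b\times c'$, so $\mu_T$ is killed too. Therefore $\pi_1(Z_0\sm\Lambda)$ is the quotient of $\pi_1(\Sigma\times\Sigma)$ by seven generators, which is $\langle a\rangle\cong\Z$. It follows that $Z_0$ is simply connected.

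The same argument with the torus $b\times c_1$ shows that the meridian of $S_0$ is null-homotopic in $Z_0\sm S_0$. So there is an immersed sphere that meets $S_0$ in one point. By tubing with a sphere in a copy of $V^c$ if necessary, we make its square odd. Remove its double points by tubing into parallel copies of $S_0$. A regular neighbourhood of its union with $S_0$ is the required submanifold.
\end{proof}

\subsection{Engulfing the torus and a knot trace}
Let $J$ be the untwisted positive Whitehead double of the right-handed trefoil, and let $-J$ be its concordance inverse. The knot $J$ has Alexander polynomial one, unknotting number one, and a Legendrian representative with Thurston--Bennequin number one \cite{AM97}. Such knots are a standard source of exotic $\R^4$s \cite[Section~9.4]{GS99}. Write $X(J)$ for the 0-trace.

The crossing change gives an immersed disc for $J$ with one double point, one minimum and no other critical points, so its complement has cyclic fundamental group. Blow up the double point with the orientation that makes the disc null-homologous. By Lemma~\ref{lem:Z0}, we obtain a null-homologous, orientation-preserving embedding $X(-J)\subseteq Z_0$ whose complement has fundamental group $\Z$. Let $D$ be its spine, a sphere with one cone point. Make $D$ transverse to $\Lambda$, away from the cone point.

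The group $G=\pi_1(Z_0\sm(\Lambda\cup D))$ is generated by finitely many meridians of $\Lambda$ and of $D$. By finger moves of $D$ through $\Lambda$, which are isotopies of $D$, make the former commute with the latter. They then generate commuting normal subgroups $G_1$ and $G_2$, with $G/G_1\cong G/G_2\cong\Z$. Hence $[G,G]\subseteq G_1\cap G_2$ is central and $G$ is nilpotent. So $G$ is generated by one meridian of each, and $G\cong\Z^2$.

Let $C\subseteq Z_0$ be a regular neighbourhood of $\Lambda\cup D$. It is a plumbing of $T^2\times D^2$ and $X(-J)$ at $m$ positive and $m$ negative points, and we may assume that $m\geq1$.

\begin{lemma}\label{lem:engulf}
There is a closed, simply connected 4-manifold $N$ such that $C$ lies in the interior of a locally flat topological 4-ball in $\ol Z_0\#N$.
\end{lemma}

\begin{proof}
By Freedman \cite[Theorem~11.7B]{FQ90}, $X(-J)$ embeds topologically in $S^4$ so that the complement has fundamental group $\Z$. Add a small unknotted torus inside $X(-J)$ and make $m$ finger moves between it and the spine. This embeds $C$ in $S^4$, again with complement group $\Z^2$.

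The two embeddings give homomorphisms $H_1(\partial C)\to\Z^2$, whose coordinates are the linking numbers with $\Lambda$ and with $D$. They agree on the meridians, so in each coordinate their difference is a class in $H^1(C)$. We remove these differences by precomposing one embedding with diffeomorphisms of $C$.

Dragging a plumbing point around a loop in $\Lambda$ changes the $D$-coordinate on $H_1(\Lambda)$ by the intersection number with that loop. So we may assume that the difference in the $D$-coordinate vanishes on $H_1(\Lambda)$. It then comes from $H^1(D,\Lambda\cap D)$. Represent it by a map $D\to S^1$ that equals $1$ near the plumbing points and the cone point. Rotating the normal discs of $D$ by this map removes the difference. The difference in the $\Lambda$-coordinate comes from $H^1(\Lambda,\Lambda\cap D)\cong H^1(C)$, and is removed by rotating the normal discs of $\Lambda$ in the same way.

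The two exteriors of $C$ now have classifying maps to $T^2$ that agree on the boundary. Their union has vanishing Kirby--Siebenmann invariant, because $\ol Z_0$ and $S^4$ do. Sum the exteriors with copies of $\CP^2$ and $\ol{\CP}{}^2$ so that both have non-spin universal cover and the union has signature zero. Then the union vanishes in $\Omega_4^{\mathrm{STop}}(T^2)\cong\Z\oplus\Z/2$, which is the bordism group of their normal 1-type. By Kreck's theorem \cite{Kre99}, null-bordism over the normal 1-type implies homeomorphism rel.\ boundary after summing with copies of $S^2\times S^2$; see \cite[Theorem~2.4]{KOPR26} for this formulation.

So there is a homeomorphism $\ol Z_0\#N\cong S^4\#N'$ that is the identity on $C$, with the connected sums formed away from $C$. The complement of the summand $N'$ is the required ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Rp}]
Let $U$ be a smoothing of $N\sm\{\mathrm{pt}\}$ given by Theorem~\ref{thm:tight}. The end sum $Z_0\natural U$, formed away from $C$, is homeomorphic rel.\ $C$ to $\ol Z_0\#N$ with five points removed. Since $C$ has connected complement, we can push these points out of the ball of Lemma~\ref{lem:engulf}. The interior of the ball is then an open subset $R_0\subseteq Z_0\natural U$ that contains $C$, is homeomorphic to $\R^4$, and has connected, noncompact complement.

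By van Kampen's theorem $\pi_1(R_0\sm\Lambda)\cong\Z$, and $\lambda$ is trivial in this group. Let $R_p$ be obtained from $R_0$ by regluing $\nu\Lambda$ with meridian $a+p\lambda$. Then $R_p$ is contractible and has the same end as $R_0$, so it is homeomorphic to $\R^4$ by \cite{Fre82}. It is an open subset of $Z_p\natural U$ with connected, noncompact complement. By Lemma~\ref{lem:tight}, it is $q$-tight with both orientations for all $q\neq p$.

Choose a compact submanifold $A_0\subseteq R_0$ containing $C$, such that $\Lambda$ is null-homologous in $A_0$ and $\lambda$ is null-homologous in $A_0\sm\Lambda$. Let $A_p\subseteq R_p$ be the result of the surgery. Suppose that $R_p$ embeds in a $p$-tight manifold, preserving orientations. Then $A_p$ lies in a $p$-good manifold $X_p$, disjoint from a port. Replace $A_p$ by $A_0$ to obtain $X_0$. By Theorem~\ref{thm:SW}\,(iv), $\SW_{X_0}\equiv\SW_{X_p}\bmod p$. So $X_0$ is $p$-good, and it contains $X(-J)$ disjoint from a port.

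Attach a $(-2)$-framed 2-handle to $X(J)$ along a meridian of $J$, and take the boundary connected sum with the nucleus $N(2)$. The result is a Stein domain, so it embeds in a closed K\"ahler surface $E$ by Lisca--Mati\'c \cite{LM97}. We have $b^+(E)\geq2$, and the torus of the nucleus is a port disjoint from $X(J)$. The fibre sum of $X_0$ and $E$ along the two ports is therefore $p$-good.

However, this fibre sum contains $X(-J)\natural X(J)$, and hence the trace $X(-J\#J)$ of a smoothly slice knot. So it contains an embedded sphere of square zero. This sphere has intersection number $\pm1$ with the class of the $(-2)$-framed handle, which contradicts Theorem~\ref{thm:SW}\,(ii).
\end{proof}

\section{The cardinality of smoothings that survive in every cover}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M_0$ be a smoothing of $M$ given by Theorem~\ref{thm:tight}. Choose a locally finite family of disjoint rays in $M_0$, one for each prime. Let $M_\cP$ be the end sum of $M_0$ with $R_p$ along the $p$th ray, for all $p\in\cP$. Each end sum replaces a half-space by a manifold homeomorphic to a half-space, so $M_\cP$ is homeomorphic to $M$. If $\cP\subseteq\cQ$ then $M_\cP$ embeds smoothly in $M_\cQ$.

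The universal cover $\wt M_\cQ$ is an end sum of $\wt M_0$ with copies of the $R_p$, for $p\in\cQ$, possibly with both orientations. By Lemma~\ref{lem:tight}\,(ii) and Theorem~\ref{thm:Rp}, it is $q$-tight with both orientations for every prime $q\notin\cQ$.

Suppose that some cover of $M_\cP$ embeds smoothly in some cover of $M_\cQ$, and let $p\in\cP$. The manifold $R_p$ is simply connected and embeds in $M_\cP$. So it embeds in every cover of $M_\cP$, hence in a cover of $M_\cQ$, and hence in $\wt M_\cQ$. By Theorem~\ref{thm:Rp}, $\wt M_\cQ$ fails to be $p$-tight for one of its orientations. Therefore $p\in\cQ$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:actions}]
The $G$-invariant smoothings of $W$ are the lifts of the smoothings of $M=W/G$. If $M$ is noncompact, the lifts of the $M_\cP$ are pairwise non-diffeomorphic by Theorem~\ref{thm:main}.

If $M$ is compact, its smoothings fall into countably many diffeomorphism types. The finitely generated group $\pi_1(M)$ has only countably many automorphisms, so the subgroup $\pi_1(W)$ has countably many images under them. Each diffeomorphism type of smoothing of $M$ thus gives rise to at most countably many diffeomorphism types of smoothing of $W$.
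\end{proof}

\begin{thebibliography}{KOPR26}

\bibitem[AM97]{AM97} S.~Akbulut and R.~Matveyev, \emph{Exotic structures and adjunction inequality}, Turkish J. Math. \textbf{21} (1997).

\bibitem[ADK03]{ADK03} D.~Auroux, S.~K. Donaldson, and L.~Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. \textbf{326} (2003).

\bibitem[BE98]{BE98} \v{Z}.~Bi\v{z}aca and J.~Etnyre, \emph{Smooth structures on collarable ends of 4-manifolds}, Topology \textbf{37} (1998).

\bibitem[BIP08]{BIP08} D.~Burago, S.~Ivanov, and L.~Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Groups of diffeomorphisms, Adv. Stud. Pure Math. \textbf{52}, 2008.

\bibitem[CG19]{CG19} J.~S. Calcut and R.~E. Gompf, \emph{On uniqueness of end sums and 1-handles at infinity}, Algebr. Geom. Topol. \textbf{19} (2019).

\bibitem[Cas86]{Cas86} A.~J. Casson, \emph{Three lectures on new infinite constructions in 4-dimensional manifolds}, \`A la recherche de la topologie perdue, Progr. Math. \textbf{62}, Birkh\"auser, 1986.

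\bibitem[FP21]{FP21} J.~Fine and D.~Panov, \emph{Symplectic domination}, Bull. Lond. Math. Soc. \textbf{53} (2021).

\bibitem[FPS07]{FPS07} R.~Fintushel, B.~D. Park, and R.~J. Stern, \emph{Reverse engineering small 4-manifolds}, Algebr. Geom. Topol. \textbf{7} (2007).

\bibitem[FS81]{FS81} R.~Fintushel and R.~J. Stern, \emph{An exotic free involution on $S^4$}, Ann. of Math. \textbf{113} (1981).

\bibitem[FS95]{FS95} R.~Fintushel and R.~J. Stern, \emph{Immersed spheres in 4-manifolds and the immersed Thom conjecture}, Turkish J. Math. \textbf{19} (1995).

\bibitem[Fre82]{Fre82} M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem[FQ90]{FQ90} M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[GRW17]{GRW17} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds.~II}, Ann. of Math. \textbf{186} (2017).

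\bibitem[Gom85]{Gom85} R.~E. Gompf, \emph{An infinite set of exotic $\R^4$'s}, J. Differential Geom. \textbf{21} (1985).

\bibitem[Gom93]{Gom93} R.~E. Gompf, \emph{An exotic menagerie}, J. Differential Geom. \textbf{37} (1993).

\bibitem[Gom95]{Gom95} R.~E. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995).

\bibitem[Gom17]{Gom17} R.~E. Gompf, \emph{Minimal genera of open 4-manifolds}, Geom. Topol. \textbf{21} (2017).

\bibitem[GM93]{GM93} R.~E. Gompf and T.~S. Mrowka, \emph{Irreducible 4-manifolds need not be complex}, Ann. of Math. \textbf{138} (1993).

\bibitem[GS99]{GS99} R.~E. Gompf and A.~I. Stipsicz, \emph{4-manifolds and Kirby calculus}, Grad. Stud. Math. \textbf{20}, Amer. Math. Soc., 1999.

\bibitem[KOPR26]{KOPR26} D.~Kasprowski, P.~Orson, M.~Powell, and A.~Ray, \emph{Stably exotic fillings of 3-manifolds}, preprint, 2026.

\bibitem[Kor02]{Kor02} M.~Korkmaz, \emph{Low-dimensional homology groups of mapping class groups: a survey}, Turkish J. Math. \textbf{26} (2002).

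\bibitem[Kre99]{Kre99} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. \textbf{149} (1999).

\bibitem[LM97]{LM97} P.~Lisca and G.~Mati\'c, \emph{Tight contact structures and Seiberg--Witten invariants}, Invent. Math. \textbf{129} (1997).

\bibitem[MMS97]{MMS97} J.~W. Morgan, T.~S. Mrowka, and Z.~Szab\'o, \emph{Product formulas along $T^3$ for Seiberg--Witten invariants}, Math. Res. Lett. \textbf{4} (1997).

\bibitem[Qui71]{Qui71} D.~Quillen, \emph{Elementary proofs of some results of cobordism theory using Steenrod operations}, Adv. Math. \textbf{7} (1971).

\bibitem[Qui82]{Qui82} F.~Quinn, \emph{Ends of maps.~III. Dimensions 4 and 5}, J. Differential Geom. \textbf{17} (1982).

\bibitem[Tau87]{Tau87} C.~H. Taubes, \emph{Gauge theory on asymptotically periodic 4-manifolds}, J. Differential Geom. \textbf{25} (1987).

\bibitem[Tau94]{Tau94} C.~H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994).

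\bibitem[Tau95]{Tau95} C.~H. Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. \textbf{2} (1995).

\bibitem[Tau01]{Tau01} C.~H. Taubes, \emph{The Seiberg--Witten invariants and 4-manifolds with essential tori}, Geom. Topol. \textbf{5} (2001).

\bibitem[Tay97]{Tay97} L.~R. Taylor, \emph{An invariant of smooth 4-manifolds}, Geom. Topol. \textbf{1} (1997).

\bibitem[Thu76]{Thu76} W.~P. Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. \textbf{55} (1976).

\end{thebibliography}

\end{document}
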